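# Walls of Weyl chambers and the congruence subgroup problem in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a central division algebra over a number field. We prove Serre's congruence subgroup conjecture for $\mathrm{SL}_1(D)$ whenever the $S$-rank is at least $10$ and $S$ contains a place that splits $D$. In particular, the cocompact lattices in $\mathrm{SL}_n(\mathbb R)$, $n\ge 11$, given by orders in rational division algebras have the congruence subgroup property. We also prove that in every cocompact irreducible lattice of rank $r\ge2$, a subgroup of index $V$ has abelianization of order at most $\exp O(V^{1/(2r-2)}\log^4V)$. Both results come from one comparison: a path of length $\ell$ reaches only $e^{O(\ell)}$ sheets of a cover, while a wall of size $\ell$ samples about $\ell^{r-1}$ points of the base.

## 1. Introduction

Let $\mathbf G$ be an absolutely almost simple, simply connected group over a number field $k$. Let $S$ be a finite set of places containing the archimedean places and no finite place at which $\mathbf G$ is anisotropic. An $S$-arithmetic congruence subgroup $\Gamma<\mathbf G(k)$ is an irreducible lattice in $G=\prod G_v$, where $G_v=\mathbf G(k_v)$ and $v$ runs over the isotropic places in $S$. Throughout, we assume that
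$$r:=\sum_{v\in S}\operatorname{rank}_{k_v}\mathbf G\ge2$$
and that $\mathbf G$ is anisotropic over $k$, so that $\Gamma$ is cocompact. Up to commensurability and isogeny, every cocompact irreducible lattice in a higher rank semisimple real Lie group is of this form [Ma].

Frączyk, Mellick and Wilkens [FMW] proved that along Benjamini–Schramm convergent sequences of higher rank lattices, the number of generators is sublinear in the covolume. The same follows for the first mod-$p$ Betti number. The homology is expected to be far smaller, because the finite index subgroups of $\Gamma$ should be essentially the congruence subgroups.

The *congruence kernel* $C^S$ is the kernel of the map from the profinite completion of $\Gamma$ to its congruence completion. Serre [Ser] conjectured that $C^S$ is finite when $r\ge2$. The conjecture is known for isotropic groups. It is also known for anisotropic groups of most types other than $A$, by work of Kneser, Rapinchuk and Tomanov; see [PR2]. These proofs use large algebraic subgroups, and $\mathrm{SL}_1(D)$ may have no proper connected subgroups except tori. For this group Prasad and Rapinchuk [PR3] treated certain infinite sets $S$. We know of no published case with $S$ finite.

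**Theorem A.** *Suppose that $\mathbf G$ has type $A_{n-1}$, that it splits over some place in $S$, and that $r\ge10$. If $\mathbf G$ is an outer form, assume the Margulis–Platonov conjecture for $\mathbf G(k)$. Then $C^S$ is central and finite.*

The Margulis–Platonov conjecture, recalled in Section 6, is a theorem for inner forms [Seg, SS]. Thus Theorem A is unconditional for $\mathrm{SL}_1(D)$. When $D$ has odd degree at least $11$, it settles Serre's conjecture for every $k$ and every $S$ as above. A central congruence kernel is dual to the metaplectic kernel, which is computed in [PR1]. This gives the following.

**Corollary 1.1.** *Let $\mathcal O$ be an order in a central division algebra of degree $n\ge11$ over $\mathbb Q$ that splits over $\mathbb R$. Every finite index subgroup of the cocompact lattice $\mathrm{SL}_1(\mathcal O)<\mathrm{SL}_n(\mathbb R)$ contains $\mathrm{SL}_1(\mathcal O)\cap(1+m\mathcal O)$ for some $m\geq1$.*

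We deduce Theorem A from two bounds on finite quotients. The first holds in every type and every rank $r\ge2$.

**Theorem B.** *If $\Lambda\le\Gamma$ has index at most $V$, where $V\ge3$, then*
$$\log|H_1(\Lambda,\mathbb Z)|\ll_\Gamma V^{1/(2r-2)}(\log V)^4.$$

For subgroups of a fixed lattice, Theorem B turns the sublinear bound of [FMW, Theorem B] into a power saving. It does the same for the sublinear bound on torsion, proved by Abért, Gelander and Nikolov [AGN] for right-angled lattices and by Slutsky [Sl] in general.

**Theorem C.** *Suppose that some factor of $G$ is $\mathrm{SL}_n$ of a local field. Let $F$ be a nontrivial finite group. If $\Lambda\le\Gamma$ has index at most $V$, where $V\ge3$, and $\Lambda$ surjects onto $F^d$, then*
$$d\ll_{\Gamma,F}V^{2/(r-1)}(\log V)^4.$$

Once Theorem A is known, the bound on homology improves again.

**Corollary 1.2.** *Under the hypotheses of Theorem A, every subgroup $\Lambda\le\Gamma$ of index $V\ge2$ satisfies $|H_1(\Lambda,\mathbb Z)|\le V^{O(1)}$. In particular $\dim H_1(\Lambda,\mathbb F_p)\ll\log V$, uniformly in $p$.*

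*Proof.* Each character of $\Lambda$ occurs in an irreducible representation of $\Gamma$ of dimension at most $V$, and each such representation contains at most $V$ of them. By Theorem A and [LM], there are $V^{O(1)}$ such representations. ∎

### 1.1. Walls

The unbounded borders in [FMW] come from tori of dimension $r-1$. We use such tori quantitatively. Given a finite cover of $\Lambda\backslash G$, we flow one sheet for time $\ell$ inside a Weyl chamber. The resulting measure is almost invariant under a minimal parabolic subgroup, and it occupies at most $e^{O(\ell)}$ sheets.

We then find configurations at which one past trajectory can be exchanged for another without changing the sheet. They are rare, of measure $V^{-1}$ or $V^{-2}$. However, a wall of size $\ell$ has about $\ell^{r-1}$ points, so almost every wall meets them once $\ell$ is a small power of $V$. The exchange then makes the measure almost invariant under a simple factor of $G$. A spectral gap forces it to fill the cover, which bounds the number of sheets.

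This is an effective form of the argument behind Margulis's factor and normal subgroup theorems [Ma]. For other developments of that argument, see Frączyk–Gelander [FG] and the effective results of Gekhtman, Machado, Solan and Yifrach [GMSY]. The exchange in Section 4 resembles the pairing of orbits at an encounter used by Sieber and Richter [SR].

In the other direction, an infinite congruence kernel has a simple quotient with infinitely many conjugates. This observation underlies the criteria of Platonov–Rapinchuk [PlR] and Lubotzky [Lu]. We show that a fixed power of $V$ of these conjugates are defined on one subgroup of index $V$. For $r\ge10$, that contradicts Theorem B or Theorem C.

### 1.2. Outline

Section 2 contains the spectral input, and Section 3 the argument along walls. We prove Theorem B in Section 4, Theorem C in Section 5, and Theorem A in Section 6. Section 7 lists the cases that remain open.

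### 1.3. Frequent notation

We write $f\ll g$ for $f=O(g)$. Constants may depend on $\Gamma$ and $F$, but never on $\Lambda$ or $V$. Fix a faithful matrix representation of $\mathbf G$. Put $|g|=\log\max(\|g\|,\|g^{-1}\|)$ and $B_\eta=\{g\in G:\|g^{\pm1}-1\|\le\eta\}$. The quotient $Y=\Lambda\backslash G$ carries its invariant probability measure, and $\pi(g)f(y)=f(yg)$.

Let $P=ZN$ and $ZN^-$ be opposite minimal parabolic subgroups of $G$, with simple roots $\alpha_1,\dots,\alpha_r$. For each $i$, take a cocharacter of the maximal split torus that pairs positively with $\alpha_i$ and trivially with the other simple roots. Let $a_i$ be its value at a scalar of absolute value less than $1$. The group $A=\langle a_1,\dots,a_r\rangle\cong\mathbb Z^r$ is central and cocompact in $Z$. For $a$ deep in the semigroup generated by the $a_i$, the map $x\mapsto axa^{-1}$ contracts $N$ and expands $N^-$.

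Let $L_i$ be the standard Levi subgroup whose only simple root is $\alpha_i$. Let $U_i\le N$ and $U_i^-\le N^-$ be the corresponding unipotent radicals, and put $P_i^-=L_iU_i^-$. Every $a_j$ with $j\neq i$ centralizes $L_i$. We use the standard fact that a subgroup of $G$ containing $P$ is a standard parabolic subgroup.

## 2. Spectral gap

We need a gap that is uniform over all finite index subgroups, congruence or not. The next lemma is in the spirit of the multiplicity argument of Sarnak and Xue [SX]; see [MY] for recent work on gaps without property (T). We include a proof for completeness.

**Lemma 2.1.** *For each factor $G_v$ there are a symmetric, compactly supported probability density $\mu_v$ on $G_v$ and $\epsilon>0$ such that $\|\pi(\mu_v)\|\le1-\epsilon$ on $L^2_0(\Lambda\backslash G)$ for every finite index subgroup $\Lambda\le\Gamma$.*

*Proof.* If $G=G_v$, this is property (T). Otherwise let $\mu_v$ be the convolution square of a symmetric density with generating support, so that $\pi(\mu_v)\ge0$. By Clozel's theorem [Cl], $G_v$ has a spectral gap on congruence quotients. Hence $\pi(\mu_v)\le1-\epsilon_0$ on $L^2_0(\Gamma\backslash G)$ for some $\epsilon_0>0$.

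Put $\epsilon=\epsilon_0/8$, and let $\mathcal E\subset L^2(\Lambda\backslash G)$ be the spectral subspace of $\pi(\mu_v)$ for $[1-\epsilon,1]$. Let $f_1,\dots,f_d\in\mathcal E$ be orthonormal, and let $m=[\Gamma:\Lambda]$. Form the $m\times d$ matrix
$$T(g)=m^{-1/2}\big(f_j(\sigma g)\big)_{\sigma\in\Lambda\backslash\Gamma,\ j\le d}.$$
Then $|T|=(T^*T)^{1/2}$ is a function on $\Gamma\backslash G$, and $\int|T|^2=I$.

The map $T\mapsto|T|$ is $\sqrt2$-Lipschitz for the Hilbert–Schmidt norm [AY]. Therefore $\langle(1-\pi(\mu_v))|T|,|T|\rangle\le2\epsilon d$. With $E=\int|T|$, the gap on $\Gamma\backslash G$ gives
$$\operatorname{tr}(I-E^2)=\int\big\||T|-E\big\|^2\le d/4.$$
Since $0\le E\le I$, we also have $\|I-E\|^2\le\operatorname{tr}(I-E^2)$. Thus $\int\|I-|T|\|^2\le d/2$. But $|T|$ has rank at most $m$, so the integrand is at least $d-m$. Hence $\dim\mathcal E\le2m$.

Any other factor of $G$ preserves $\mathcal E$. It has no nontrivial finite-dimensional unitary representations, so it fixes $\mathcal E$ pointwise. It is ergodic by strong approximation, so $\mathcal E$ consists of constants. ∎

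Let $\psi$ be the normalized indicator function of $B_\eta$ for $\eta=\exp(-(\log V)^{3/2})$.

**Lemma 2.2.** *If $a\in A$ and $|a|\gg(\log V)^2$, then for large $V$ the operator $\pi(\psi)\pi(a)\pi(\psi)$ has norm at most $\exp(-\epsilon'(\log V)^2)$ on $L_0^2(\Lambda\backslash G)$. Here $\epsilon'>0$ is independent of $\Lambda$.*

*Proof.* We use the following standard theorem [CHH; GN, Chapter 5]. If each factor of $G$ has a spectral gap in a unitary representation, then some tensor power of that representation is weakly contained in the regular representation $\lambda_G$. By Lemma 2.1 it applies to $\bigoplus_\Lambda L^2_0(\Lambda\backslash G)$, say with the power $2m$.

For a probability measure $\sigma$ on $G$ and real unit vectors $f,f'$, Jensen's inequality gives
$$|\langle\pi(\sigma)f,f'\rangle|^{2m}\le\int\langle\pi(g)f,f'\rangle^{2m}\,d\sigma(g)\le\|\lambda_G(\sigma)\|.$$
For $\sigma=\psi*\delta_a*\psi$, the right side is $O(\|\psi\|_\infty^2\,\Xi(a))$, where $\Xi$ is the Harish-Chandra function. Now $\log\|\psi\|_\infty\ll(\log V)^{3/2}$, while $\Xi(a)$ decays exponentially in $|a|$. ∎

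## 3. Switching along walls

The proofs of Theorems B and C share a setting. We are given a sequence of numbers $V\to\infty$, subgroups $\Lambda\le\Gamma$ of index at most $V$, and surjections $\rho:\Lambda\to Q$ onto finite groups. We suppress the index of the sequence, and all limits are taken along it.

We work on $G^e$, where $e=1$ or $e=2$. **When $e=2$, we assume that $Q$ is abelian**, and we extend $\rho$ to $\Lambda^2$ by $\rho(\lambda,\lambda')=\rho(\lambda)\rho(\lambda')$. Put
$$\kappa=\begin{cases}2/(r-1)&\text{if }e=1,\\ 1/(2r-2)&\text{if }e=2,\end{cases}$$
$$s=\lceil(\log V)^2\rceil,\qquad M=\lceil V^\kappa\log V\rceil,\qquad \ell=\lceil V^\kappa(\log V)^4\rceil.$$
Note that $sM=o(\ell)$.

### 3.1. An almost $P$-invariant measure

Fix a nonnegative $\omega_0\in C_c(G)$ with $\sum_{\gamma\in\Gamma}\omega_0(\gamma^{-1}g)=1$ for all $g$. Write $\Gamma=\bigsqcup_\sigma\Lambda\sigma$, and define $\omega:G\to\operatorname{Prob}(Q)$ by
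$$\omega(g)=\sum_{\lambda\in\Lambda}\sum_\sigma\omega_0\big((\lambda\sigma)^{-1}g\big)\,\delta_{\rho(\lambda)}.$$
Then $\omega(\lambda g)=\rho(\lambda)\omega(g)$. Moreover, $\sup_g\|\omega(gh)-\omega(g)\|_1\to0$ as $h\to1$, uniformly in $\Lambda$ and $\rho$.

Let $Z_\ell$ be the product of a fixed relatively compact fundamental domain for $A$ in $Z$ with the box $\{a_1^{j_1}\cdots a_r^{j_r}:\ell\le j_i<2\ell\}$. Let $\Omega_1(g)$ be the average of $\omega(gz^{-1})$ over $z\in Z_\ell$. When $e=2$, put $\Omega_2(g,g')=\Omega_1(g)*\Omega_1(g')$, with convolution taken in $Q$. Write $\Omega=\Omega_e$.

**Lemma 3.1.**

1. *$\Omega(\lambda g)=\rho(\lambda)\Omega(g)$ for all $\lambda\in\Lambda^e$.*
2. *If $\ell'=o(\ell)$, then $\|\Omega(gp)-\Omega(g)\|_1\to0$, uniformly over $g\in G^e$ and $p\in P^e$ with $|p|\le\ell'$.*
3. *For a fixed compact set $B\subset G^e$ and any $g$, the union of the supports of the $\Omega(gh)$, $h\in B$, has at most $e^{O(\ell)}$ elements.*

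*Proof.* All three statements pass from $\Omega_1$ to $\Omega_2$, the first because $Q$ is abelian. So let $e=1$. Statement (1) is clear.

For (2), write $p=nz'$ with $n\in N$, $z'\in Z$ and $|n|,|z'|=o(\ell)$. Translation by $z'$ changes a proportion $o(1)$ of $Z_\ell$. Also $\omega(gnz^{-1})=\omega(gz^{-1}\cdot znz^{-1})$, and $znz^{-1}\to1$ uniformly over $z\in Z_\ell$.

For (3), the elements $\lambda\sigma$ that contribute lie in a left translate of a set $\{h:|h|\ll\ell\}$. Such a translate contains $e^{O(\ell)}$ elements of $\Gamma$. ∎

Let $X=\ker\rho\backslash G^e$. This is a cover of $Y^e$ with deck group $Q$. A function $\varphi$ on $X$ corresponds to the equivariant map $\Phi:G^e\to\mathbb R^Q$ given by $\Phi(g)(\rho(\lambda))=\varphi(\lambda^{-1}g)$. The pairing $\langle\Omega,\Phi\rangle$ descends to $Y^e$. We define a probability measure $\nu$ on $X$ by
$$\nu(\varphi)=\int_{Y^e}\langle\Omega(y),\Phi(y)\rangle\,dy.$$

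Write $\varphi^g(x)=\varphi(xg)$. Call a sequence of functions $\varphi$, one on each $X$, *admissible* if $|\varphi|\le1$ and $\|\varphi^h-\varphi\|_\infty\to0$ as $h\to1$, uniformly along the sequence. Translates of admissible sequences are admissible. Therefore
$$\mathcal I=\{g\in G^e:\ \nu(\varphi^g)-\nu(\varphi)\to0\text{ for every admissible }\varphi\}$$
is a subgroup of $G^e$. By Lemma 3.1(2), it contains $P^e$.

**Lemma 3.2.** *If $\mathcal I$ contains $G_v^e$ for some factor $G_v$, then $\log|Q|=O(\ell)$.*

*Proof.* Write $G^e=H\times H'$ with $H=G_v^e$. Convolving functions bounded by $1$ with a fixed $L^1$ probability density $\phi$ on $G^e$ produces an admissible sequence. Hence $\|\nu*\delta_h*\phi-\nu*\phi\|_1\to0$ for each $h\in H$.

Fix a compactly supported probability density $\phi'$ on $H'$. For a probability density $\phi_1$ on $H$, put $f_{\phi_1}=\nu*(\phi_1\otimes\phi')$. Dominated convergence gives $\|f_{\phi_1*\phi_0}-f_{\phi_0}\|_1\to0$ for any two densities $\phi_0,\phi_1$. Taking $\phi_0$ in an approximate identity, we obtain $\|f_{\phi_1}-f_{\phi_2}\|_1\to0$ for any fixed $\phi_1,\phi_2$.

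Fix $\phi_1$ with compact support, and regard $f=f_{\phi_1}$ as a density on $X$. It follows that $\|f^h-f\|_1\to0$ for each $h\in H$. Thus $\sqrt f$ is almost $H$-invariant in $L^2(X)$.

The space $X$ is a quotient of $((\ker\rho\cap\Lambda)\backslash G)^e$, where $\rho$ is here restricted to one copy of $\Lambda$. So Lemma 2.1 gives a uniform gap for $H$ on $L^2_0(X)$, and therefore $\|\sqrt f-1\|_2\to0$. In particular the support of $f$ has measure tending to $1$. By Lemma 3.1(3), its measure is at most $e^{O(\ell)}/|Q|$. ∎

### 3.2. Spreading and switching

For $1\le i\le r$, define a finite subset of the $i$-th wall:
$$W_i=\Big\{\prod_{j\ne i}a_j^{sm_j}:1\le m_j\le M\Big\}.$$
An element $c\in W_i^e$ centralizes $L_i^e$ and satisfies $|c|=o(\ell)$. For $u$ in a fixed compact subset of $(U_i^-)^e$, we have $c^{-1}uc\to1$ uniformly.

A random point $y\in Y^e$ *spreads* if the law of $yc$, with $c$ independent and uniform in $W_i^e$, is within $o(1)$ of the invariant measure in total variation.

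**Lemma 3.3.** *Suppose that $y$ has a density $\theta$ satisfying*
$$\theta-1\in L^2_0(Y)^{\otimes e},\qquad\|\theta\|_2^2=o\big(M^{e(r-1)}\big),\qquad\|\pi(\psi^{\otimes e})\theta-\theta\|_1\to0.$$
*Then $y$ spreads.*

*Proof.* By the last condition, we may replace $\theta$ by $\pi(\psi^{\otimes e})\theta$. Expand the square of the $L^2$ norm of
$$\frac1{|W_i^e|}\sum_c\pi(c^{-1})\pi(\psi^{\otimes e})(\theta-1).$$
The diagonal terms contribute at most $\|\theta\|_2^2/|W_i^e|=o(1)$. If $c\neq c'$, then some coordinate $a$ of $c'c^{-1}$ has $|a|\gg s$. By Lemma 2.2 and the first condition, the corresponding inner product is at most $V^{O(1)}\exp(-\epsilon'(\log V)^2)=o(1)$. ∎

**Proposition 3.4 (Switching).** *Let $g\in L_i^e$. Suppose that for every small $\eta>0$ and all large $V$ there is a random pair $(z,z')$ of elements of $G^e$ with the following properties.*

- **(S1)** *$\|\Omega(z)-\Omega(z')\|_1\to0$ uniformly.*
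- **(S2)** *$z^{-1}z'=lu$, where $l\in L_i^e\cap gB_{O(\eta)}^e$ and $u$ lies in a fixed compact subset of $(U_i^-)^e$.*
- **(S3)** *The images of $z$ and of $z'$ in $Y^e$ both spread.*

*Then $g\in\mathcal I$.*

*Proof.* Let $\varphi$ be admissible, and let $c$ be independent and uniform in $W_i^e$. By (S3) and Lemma 3.1(2),
$$\nu(\varphi^g)=\mathbb E\langle\Omega(zc),\Phi(zcg)\rangle+o(1)=\mathbb E\langle\Omega(z),\Phi(zcg)\rangle+o(1).$$
In the same way,
$$\nu(\varphi)=\mathbb E\langle\Omega(z'),\Phi(z'c)\rangle+o(1).$$
By (S2), we have $z'c=zcg\cdot(g^{-1}l)(c^{-1}uc)$, and this lies in $zcgB^e_{O(\eta)}$ for large $V$. Together with (S1), this bounds $\limsup|\nu(\varphi^g)-\nu(\varphi)|$ by the modulus of continuity of $\varphi$ at $O(\eta)$. Let $\eta\to0$. ∎

## 4. Abelian covers

Here we prove Theorem B. The idea is to run two trajectories. When they meet in $Y$, we exchange their pasts, which does not change the sum of their homology classes.

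*Proof of Theorem B.* Take $e=2$. If the theorem fails, there is a sequence as in Section 3 with $Q$ abelian and $\log|Q|/\ell\to\infty$. We show that $(g,g^{-1})\in\mathcal I$ for every $i$ and every $g\in L_i$.

The set $P_i^-U_i$ is an open neighborhood of $L_i$. For $h$ near $g$, write
$$h=qu,\qquad h^{-1}=q'u',\qquad q,q'\in P_i^-,\quad u,u'\in U_i.$$
The map $h\mapsto uq'$ is a local diffeomorphism at $g$. Indeed, let $h=g\exp(X_0+X_-+X_+)$, with components in the Lie algebras of $L_i$, $U_i^-$ and $U_i$. To first order, $uq'=\exp(X_+-X_0-X_-)g^{-1}$.

Let $h$ be uniform in $gB_\eta$. Independently, let $z_1$ be uniform in a fundamental domain for $\Lambda$ in $G$. Put
$$z_2=z_1h,\qquad z_1'=z_1q=z_2u^{-1},\qquad z_2'=z_2q'=z_1u'^{-1}.$$
We check the hypotheses of Proposition 3.4 for $z=(z_1,z_2)$ and $z'=(z_1',z_2')$.

For (S1), Lemma 3.1(2) and the commutativity of $Q$ give
$$\Omega_2(z_1',z_2')=\Omega_2(z_2,z_1)+o(1)=\Omega_2(z_1,z_2)+o(1).$$
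Condition (S2) holds because $z^{-1}z'=(q,q')$ lies in $(P_i^-)^2$ and is within $O(\eta)$ of $(g,g^{-1})$.

For (S3), note that $z_1'^{-1}z_2'=uq'$. Thus the images of both $z$ and $z'$ have the form $(y,yh')$. Here $y$ is uniform in $Y$, and $h'$ is independent of $y$, with a bounded, compactly supported density $\vartheta$ that does not depend on $V$. Such a pair has uniform marginals, so its density $\theta$ satisfies $\theta-1\in L^2_0(Y)^{\otimes2}$. We also have $\theta\ll_{g,\eta}V$, so
$$\|\theta\|_2^2\ll_{g,\eta}V=o(M^{2(r-1)}).$$
Finally, $\|\pi(\psi^{\otimes2})\theta-\theta\|_1\le\|\psi*\vartheta*\psi-\vartheta\|_1\to0$. Lemma 3.3 now gives (S3).

So $\mathcal I$ is a standard parabolic subgroup of $G^2$ containing $(g,g^{-1})$ for all $g\in L_i$ and all $i$. Taking $g$ to represent a simple reflection shows that $\mathcal I=G^2$. This contradicts Lemma 3.2. ∎

## 5. Powers of a finite group

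Here we prove Theorem C. Let $G_0=\mathrm{SL}_n(k_0)$ be the given factor. We take $N\cap G_0$ upper triangular, with simple roots $\alpha_1,\dots,\alpha_{n-1}$. For $a\in A$, let $J(a)$ be the factor by which $x\mapsto axa^{-1}$ scales Haar measure on $N^-$.

Fix a sufficiently small $\delta>0$. The constants in $O(\delta)$ below do not depend on $\delta$.

**Lemma 5.1 (A short relation).** *Let $\rho_1,\dots,\rho_d:\Lambda\to F$ be homomorphisms, and let $1\le i<n$. There is $\gamma\in\Lambda$, killed by at least $d/(|F|+1)^2$ of the $\rho_j$, such that*
$$(z_0^{-1}\gamma z_0)\,\beta=a_0^{-1}p_0a_0.\tag{1}$$
*Here $z_0\in G$, the element $a_0$ is a nonnegative power of $a_i$ with $J(a_0)\ll V$, and $p_0\in P\cap B_{O(\delta)}$. The element $\beta$ lies in $N^-\cap B_{O(\delta)}$, and its $(i+1,i)$ entry in $G_0$ has absolute value greater than $\delta$.*

*Proof.* Write $a=a_i$, and let $L'$ be its centralizer in $G$. Let $R\le N$ and $R^-\le N^-$ be the block unipotent subgroups of $G_0$ for the partition $(i,n-i)$. Conjugation by $a$ contracts $R$ by a scalar and expands $R^-$ by its inverse.

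Cover $Y$ by $O(V)$ translates of $B_\delta$. For $t\ge0$, there are $\gg J(a^t)$ elements $u\in R\cap B_\delta$ such that $a^{-t}u^{-1}u'a^t\notin B_{1/2}$ for any two distinct ones. Choose $t$ so that $J(a^t)$ is a large constant times $V$. Then $|F|+1$ of the points $\Lambda ua^t$ lie in one translate of $B_\delta$.

Choose elements of $\Lambda$ that move these $|F|+1$ elements $ua^t$ into one lift of that translate. Each $\rho_j$ agrees on two of the chosen elements. Hence there are $\gamma_0\in\Lambda$, killed by at least $d/(|F|+1)^2$ of the $\rho_j$, and distinct $u_1,u_2$ such that
$$\gamma_0u_2a^t=u_1a^t\beta_0,\qquad\beta_0\in B_{O(\delta)}.$$
The separation of $u_1$ and $u_2$ gives $\gamma_0\ne1$.

Write $\beta_0=vlu$, with $v\in R^-$, $l\in L'$ and $u\in R$, all in $B_{O(\delta)}$. Then
$$\gamma_0=u_1(a^tva^{-t})\,l\,(a^tua^{-t})u_2^{-1}.$$
Since $\Gamma$ is discrete and $\delta$ is small, $a^tva^{-t}$ must have an off-diagonal entry of absolute value greater than $\delta$. Let $t_1\in[0,t]$ be the least integer for which $a^{t_1}va^{-t_1}$ has such an entry. Put $a_0=a^{t-t_1}$ and $\beta_1=a^{t_1}\beta_0a^{-t_1}$. Then $\beta_1\in B_{O(\delta)}$, and $\gamma_0u_2a_0=u_1a_0\beta_1$.

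Choose a signed permutation matrix $w\in L'\cap G_0$ such that conjugation by $w^{-1}$ moves the large entry to position $(i+1,i)$. Write $w^{-1}\beta_1w=\beta p$, with $\beta\in N^-$ and $p\in P$, both in $B_{O(\delta)}$. The element $\beta$ is the product of the $R^-$ component of $w^{-1}\beta_1w$ and an element of $N^-\cap L'$. So it has the required entry.

Finally, (1) holds with
$$\gamma=\gamma_0^{-1},\qquad z_0=u_1a_0w,\qquad p_0=(w^{-1}u_1^{-1}u_2w)(a_0p^{-1}a_0^{-1}).\qquad∎$$

*Proof of Theorem C.* Take $e=1$. If the theorem fails, there is a sequence of surjections $\Lambda\to F^d$ with $V\to\infty$ and $d/\ell\to\infty$.

Apply Lemma 5.1 for $i=1,\dots,n-1$ in turn, each time keeping only the coordinates that kill the new relation. We obtain a surjection $\rho:\Lambda\to Q=F^{d'}$ with $d'\gg d$, whose kernel contains a relation (1) for every $i<n$.

For each $i$, the $L_i$ component of $\beta\in P_i^-$ is a lower elementary matrix in $G_0$. It stays in a compact set that avoids the identity. After passing to a subsequence, it converges to some $g_i\ne1$. We claim that $g_i\in\mathcal I$.

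Fix $i$. For $v\in N^-$ and $u\in U_i$ near the identity, let $u^v\in U_i$ be determined by $vu^vP_i^-=uP_i^-$. For $b\in P\cap L_i$, put
$$\mathcal H(v,u,b)=v\,u^v\,b.$$
This is an analytic chart from a neighborhood of the identity in $N^-\times U_i\times(P\cap L_i)$ to $G$. It satisfies
$$\mathcal H(v,u,b)P=vP,\qquad\mathcal H(v,u,b)P_i^-=uP_i^-,\qquad\mathcal H(v,1,1)=v.$$
For $x\in N^-$ near the identity, define $p_0\cdot x\in N^-$ by $(p_0\cdot x)P=p_0xP$.

Choose $x\in N^-$, $u\in U_i$ and $b\in P\cap L_i$ independently, with fixed Lipschitz densities supported in $B_\eta$. Set
$$z=z_0\,\mathcal H\big(a_0^{-1}(p_0\cdot x)a_0,\ u,\ b\big),\qquad z'=z_0\,\mathcal H\big(\beta a_0^{-1}xa_0,\ u,\ b\big).$$
We check the hypotheses of Proposition 3.4.

For (S1), equation (1) gives
$$\gamma z'P=z_0a_0^{-1}p_0xP=zP.$$
The element $z^{-1}\gamma z'\in P$ has size $O(\log V)$, again by (1). Since $\rho(\gamma)=1$, Lemma 3.1 gives $\Omega(z')=\Omega(\gamma z')=\Omega(z)+o(1)$.

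For (S2), we have $zP_i^-=z'P_i^-$. Also $z_0^{-1}z\in B_{O(\eta)}$ and $z_0^{-1}z'\in\beta B_{O(\eta)}$. Thus $z^{-1}z'$ lies in $P_i^-$ and is within $O(\eta)$ of $\beta$. For large $V$, its $L_i$ component is within $O(\eta)$ of $g_i$.

For (S3), the chart $\mathcal H$ is fixed, and the maps $x\mapsto p_0\cdot x$ form a relatively compact family of analytic diffeomorphisms. Conjugation by $a_0^{-1}$ on $N^-$ has Jacobian $J(a_0)^{-1}\gg V^{-1}$ and bi-Lipschitz constant $V^{O(1)}$. Hence $z_0^{-1}z$ and $z_0^{-1}z'$ have densities on $G$ that are supported in a fixed compact set, bounded by $O_\eta(V)$, and Lipschitz with constant $O_\eta(V^{O(1)})$.

The Haar volume of $Y$ is $O(V)$. So the density $\theta$ on $Y$ of either point satisfies
$$\|\theta\|_2^2\ll_\eta V^2=o(M^{r-1}).$$
The Lipschitz bound gives $\|\pi(\psi)\theta-\theta\|_1\to0$. Lemma 3.3 now gives (S3), and the claim follows.

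The group $\mathcal I\cap G_0$ contains the upper triangular subgroup and every $g_i$, so it equals $G_0$. Lemma 3.2 gives $d'=O(\ell)$, a contradiction. ∎

## 6. The congruence kernel

In this section $\mathbf G$ has type $A_{n-1}$ and splits over a place in $S$. Let $\widehat G$ and $\overline G$ be the completions of $\mathbf G(k)$ for the $S$-arithmetic and $S$-congruence topologies. By strong approximation, $\overline G$ is the restricted product of the groups $\mathbf G(k_v)$ over $v\notin S$. Writing $C=C^S$, we have an exact sequence
$$1\to C\to\widehat G\to\overline G\to1.$$
The closure $\widehat\Gamma$ of $\Gamma$ in $\widehat G$ is its profinite completion. It is open and contains $C$.

Let $G_{\rm an}$ be the product of the compact groups $\mathbf G(k_v)$ over the finitely many anisotropic finite places. We use two inputs; see [PR1, PR2].

- **The Margulis–Platonov property**, which we assume. Every noncentral normal subgroup of $\mathbf G(k)$ is the preimage of an open normal subgroup of $G_{\rm an}$.
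- **Finiteness of central quotients**, which follows from finiteness of the metaplectic kernel. If $C'\le C$ is closed and normal in $\widehat G$, and $C/C'$ is central in $\widehat G/C'$, then $C/C'$ is finite.

### 6.1. Simple quotients

Let $\widehat G^0$ be the kernel of $\widehat G\to G_{\rm an}$, and put $C_0=\overline{[C,\widehat G^0]}$. The next lemma is a standard reduction; compare [PlR, PR3].

**Lemma 6.1.** *The group $C/C_0$ is finite and central in $\widehat G/C_0$. We have $C_0=\overline{[C_0,\widehat G^0]}$, and no proper open subgroup of $C_0$ is normal in $\widehat G$.*

*Proof.* By the Margulis–Platonov property, every open normal subgroup of finite index in $\widehat G$ contains $\widehat G^0$. Hence so does every closed normal cocompact subgroup. The closed commutator subgroup of $\widehat G^0$ is cocompact, because $\mathbf G(k_v)$ is perfect at isotropic places. Thus $\widehat G^0$ is topologically perfect. The three subgroups lemma now gives $C_0=\overline{[C_0,\widehat G^0]}$.

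Work modulo $C_0$, and let $x$ lie over $G_{\rm an}$. The commutators $[x,y]$ with $y\in\widehat G^0$ lie in $C/C_0$, which is central in $\widehat G^0/C_0$. So $y\mapsto[x,y]$ is a homomorphism from a topologically perfect group to an abelian group, and it is trivial. Therefore $C/C_0$ is central, and hence finite.

If $C'\le C_0$ is open and normal in $\widehat G$, the centralizer of $C_0/C'$ is open, normal and of finite index. It contains $\widehat G^0$, so $C'=C_0$. ∎

It remains to prove that $C_0=1$. Suppose otherwise, and choose a continuous surjection $\rho:C_0\to F$ onto a finite simple group.

We call the $\widehat G$-conjugates of $\rho$ *lamps*. When $F$ is abelian, lamps are vectors in $\operatorname{Hom}(C_0,F)$. When $F$ is nonabelian, we identify two lamps if they have the same kernel. Call $d$ lamps *independent* if together they map $C_0$ onto $F^d$. This means linearly independent in the abelian case, and distinct in the nonabelian case. The group $\widetilde G=\widehat G/C_0$ permutes the lamps transitively, with open stabilizers. By Lemma 6.1 there are infinitely many lamps.

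Let $v\notin S$ be an isotropic place. An abelian unipotent subgroup of $\mathbf G(k_v)$ is uniquely divisible, so it has a canonical continuous lift to the finite central extension $\widetilde G$. The lifts of the one-parameter unipotent subgroups generate a closed normal subgroup $\widetilde G_v$ that maps onto $\mathbf G(k_v)$. It has no proper subgroup of finite index, and it is perfect.

Call $v$ *active* if $\widetilde G_v$ moves some lamp. By normality, it then moves every lamp. Some place is active. Otherwise the closed subgroup generated by all the $\widetilde G_v$ would be cocompact and would fix $\rho$, leaving only finitely many lamps.

### 6.2. Counting lamps

**Proposition 6.2.** *Let $v$ be active. For arbitrarily large $V$, some subgroup of $\Gamma$ of index at most $V$ surjects onto $F^d$ with $d\gg V^b$. We may take:*

1. *$b=b_0:=1/\big([k:\mathbb Q](\dim\mathbf G)^2\big)$ in all cases;*
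2. *$b=1/4$ if $\mathbf G$ splits over $k_v$ and $F$ is nonabelian;*
3. *$b=1/(n+1)$ if $\mathbf G$ splits over $k_v$, $F$ is abelian and $v\nmid|F|$.*

*The implied constant may depend on $v$ and $\rho$.*

*Proof.* Use the normalized absolute value on $k_v$, and let $p$ be the residue characteristic. Let $\mathcal S_m\subset\widetilde G_v$ be sets on which $\|\operatorname{Ad}g^{-1}\|\ll\tau^m$, for some $\tau>1$. We first show that the lamps $g\rho$, $g\in\mathcal S_m$, all extend to one open subgroup of $\widehat\Gamma$ of index $O(\tau^{m\dim\mathbf G})$.

Choose an open normal subgroup $O$ of $\widehat\Gamma$ with $O\cap C\subset\ker\rho$. Then $\rho$ extends to $U=OC_0$, and $g\rho$ extends to $gUg^{-1}$. The image $\widetilde U$ of $U$ in $\widetilde G$ meets $C/C_0$ trivially. The image of $U$ in $\overline G$ contains a compact open subgroup $K_v\times K^v$.

There is a uniform pro-$p$ subgroup $K_{v,m}\le K_v$, of index $O(\tau^{m\dim\mathbf G})$, with $g^{-1}K_{v,m}g\subset K_v$ for all $g\in\mathcal S_m$. Let $\mathcal K_m\le\widetilde G$ be the preimage of $K_{v,m}\times K^v$. For $g\in\mathcal S_m$ we have
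$$g^{-1}\mathcal K_mg\subset\widetilde U\times C/C_0.$$
So $g\widetilde Ug^{-1}$ contains the kernel of a continuous homomorphism $\mathcal K_m\to C/C_0$.

The groups $\mathcal K_m$ are topologically generated by a bounded number of elements. Indeed, this holds for the groups $K_{v,m}$, and $K^v$ is a quotient of an open subgroup of $\widehat\Gamma$. Hence the intersection of all these kernels has bounded index in $\mathcal K_m$. Its preimage in $\widehat\Gamma$ is the required subgroup.

This subgroup contains $C_0$, and its intersection with $\Gamma$ is dense in it. It therefore suffices to count independent lamps in $\mathcal S_m\rho$. Below we use the same notation for elements of $\mathbf G(k_v)$ and their lifts.

*(1)* Some one-parameter unipotent subgroup $u(\cdot)$ moves $\rho$, and we may assume that $u(1)$ does. By the Jacobson–Morozov theorem, there is $t$ with $tu(x)t^{-1}=u(p^2x)$ such that the eigenvalues of $\operatorname{Ad}t$ are powers $p^j$ with $|j|\le\dim\mathbf G$. Take $\mathcal S_m=u(\mathbb Z_p)t^m$ and $\tau=p^{[k:\mathbb Q]\dim\mathbf G}$.

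Since $u(p^{2m})$ moves $t^m\rho$, the orbit $\mathcal S_m\rho$ has more than $p^{2m}$ elements. If $F$ is abelian, then $u(1)$ acts on the span of this orbit with order $p^j>p^{2m}$. A matrix of order $p^j$ over the prime field $F$ has size $\gg p^j$. To see this, use Jordan blocks if $|F|=p$, and the multiplicative order of $|F|$ modulo $p^j$ otherwise. In all cases there are $\gg p^{2m}$ independent lamps, which proves (1).

For the other two cases, identify $\mathbf G(k_v)$ with $\mathrm{SL}_n(k_v)$. Let $\varpi$ be a uniformizer, and let $q$ be the size of the residue field. For a partition $(i,n-i)$, let $R_j$ be the group of upper block unipotent matrices whose off-diagonal block has entries in $\varpi^{-j}\mathcal O_v$. Put
$$t=\operatorname{diag}(\varpi^{n-i}I_i,\ \varpi^{-i}I_{n-i}),\qquad\mathcal S_m=R_0t^m=t^mR_{nm}.$$
We may take $\tau=q^n$, so the index is $O(q^{nm(n^2-1)})$.

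*(2)* Take $i=\lfloor n/2\rfloor$. The stabilizer of $\rho$ in $\widetilde G_v$ is proper and open. Its image in $\mathrm{SL}_n(k_v)$ is also proper, because $\widetilde G_v$ has no proper subgroup of finite index. By Tits's theorem [Pr], a proper open subgroup of $\mathrm{SL}_n(k_v)$ is compact. Thus $R_{nm}\rho$ contains $\gg q^{nm\,i(n-i)}$ distinct lamps. Since $i(n-i)\ge(n^2-1)/4$, this proves (2).

*(3)* Take $i=1$. The conjugates of $\bigcup_jR_j$ generate $\widetilde G_v$. After replacing $\rho$ by a conjugate, we may therefore assume that some $R_{j_0}$ moves it.

Extend scalars to an algebraic closure of the prime field $F$. Since $p\neq|F|$, the dimension of the span of $R_j\rho$ equals the number of characters of $R_j$ occurring in $\rho$. Identify these characters with classes $\xi\in k_v^{n-1}/\varpi^j\mathcal O_v^{n-1}$. For $j\ge j_0$, one of those that occur is nontrivial on $R_{j_0}$, so it has $\|\xi\|\gg1$.

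The block diagonal subgroup of $\mathrm{SL}_n$ acts on $k_v^{n-1}$ through an isogeny onto $\mathrm{GL}_{n-1}$. Hence the stabilizer of $\rho$ induces on the characters an open subgroup of $\mathrm{GL}_{n-1}(\mathcal O_v)$ that does not depend on $j$. The orbit of $\xi$ under this subgroup contains a ball of radius $\gg1$. So $\gg q^{j(n-1)}$ characters occur. Taking $j=nm$ proves (3). ∎

### 6.3. Inactive places

To use the stronger estimates, we must find an active split place. We do this by enlarging $S$.

**Lemma 6.3.** *If $S_1$ is a finite set of inactive isotropic places outside $S$, then $C^{S\cup S_1}$ is infinite.*

*Proof.* Let $C_1$ be the intersection of the kernels of all lamps. Put $\mathcal G=\widehat G/C_1$ and $E=C_0/C_1$. The group $E$ is elementary abelian or a product of copies of $F$.

For $v\in S_1$, the preimage of $\widetilde G_v$ in $\mathcal G$ acts on $E$ by inner automorphisms. In the abelian case it acts trivially. In the nonabelian case it preserves every factor, and $\widetilde G_v$ has no nontrivial homomorphism to $\operatorname{Out}(F)$. So the centralizer of $E$ in this preimage is a central extension of $\widetilde G_v$. Let $D_v$ be its closed commutator subgroup. Then $D_v$ is normal in $\mathcal G$, is topologically perfect, and maps onto $\mathbf G(k_v)$.

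Let $x\in\mathcal G$ have trivial $v$-component in $\overline G$, and consider the map $y\mapsto[x,y]$ on $D_v$. Modulo $E$, it is a homomorphism to the central group $C/C_0$, so it is trivial. It is then a homomorphism to the central subgroup $D_v\cap E$ of $D_v$, so it is trivial in $\mathcal G$. Thus every such $x$ centralizes $D_v$. It follows that the groups $D_v$ commute with each other and that $D_v\cap(C/C_1)$ is central in $\mathcal G$.

Let $D=\prod_{v\in S_1}D_v$. This is a closed normal subgroup, and $D\cap(C/C_1)$ is central. The quotient $\mathcal G/D$ is an extension of the $(S\cup S_1)$-congruence completion by the profinite group
$$E'=(C/C_1)\big/\big(D\cap(C/C_1)\big),$$
and $\mathbf G(k)$ is dense in it. The closure of an $(S\cup S_1)$-congruence subgroup in $\mathcal G/D$ is profinite and contains $E'$. Hence $E'$ is a quotient of $C^{S\cup S_1}$.

If $E'$ were finite, an open subgroup of $E$ would be central in $\mathcal G$. By Lemma 6.1, all of $E$ would then be central. The equality $C_0=\overline{[C_0,\widehat G^0]}$ would give $E=1$, which is false. ∎

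### 6.4. Proof of Theorem A

Suppose first that $r$ is so large that $2/(r-1)<b_0$. If $C_0\ne1$, then Proposition 6.2(1), applied at any active place, contradicts Theorem C. Thus $C^S$ is finite in this case. Note that $b_0$ does not depend on $S$.

Now let $r\ge10$, and suppose that $C_0\neq1$. By Chebotarev's theorem, $\mathbf G$ splits over infinitely many places $v\notin S$ with $v\nmid|F|$. If all of these were inactive, we could add finitely many of them to $S$ and reach the range just treated. That would contradict Lemma 6.3. So one of them is active.

If $F$ is nonabelian, Proposition 6.2(2) and Theorem C give
$$V^{1/4}\ll V^{2/(r-1)}(\log V)^4$$
for arbitrarily large $V$. This is false, because $2/(r-1)\le2/9$.

If $F$ is abelian, Proposition 6.2(3) and Theorem B give
$$V^{1/(n+1)}\ll V^{1/(2r-2)}(\log V)^4$$
for arbitrarily large $V$. The split place in $S$ gives $r\ge n-1$, so $2r-2>n+1$ when $n\ge6$. When $n\le5$, the same inequality follows from $r\ge10$. This is again a contradiction.

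Hence $C_0=1$. By Lemma 6.1, $C^S$ is central and finite. ∎

## 7. Further questions

Our argument does not settle Serre's conjecture in small rank. The threshold $10$ comes from comparing the exponent $2/(r-1)$ in Theorem C with the exponent $1/4$ in Proposition 6.2.

**Question 1.** Can Theorem C be improved enough to reach division algebra lattices in $\mathrm{SL}_3(\mathbb R)$, or lattices in a product of two trees?

The proof of Theorem C uses the split factor only in Lemma 5.1 and in the resulting choice of the elements $g_i$. There the unipotent radicals of the maximal parabolic subgroups are abelian.

**Question 2.** Is there an analogue of Lemma 5.1 for $\mathrm{SU}(p,q)$ that gives Serre's conjecture for its lattices in large rank?

Our bounds concern finite quotients. They do not improve the bounds of [FMW, Sl] on the number of generators.

**Question 3.** For $\Gamma$ as in Corollary 1.1, is there $\epsilon>0$ such that every subgroup of index $V$ is generated by $O(V^{1-\epsilon})$ elements?
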